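\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmR}{Rigidity Theorem}
\newtheorem*{thmM}{Theorem on the Monotone Model}
\newtheorem*{thmD}{Global Pinched Polydisk Model for Dendritic Polynomials}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\uc}{\mathbb S}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cdisk}{\overline{\mathbb D}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Th}{\Theta}
\newcommand{\M}{\mathcal M}
\newcommand{\Hc}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\lam}{\mathcal L}
\newcommand{\poly}{\mathrm{Poly}}
\newcommand{\crp}{\mathrm{CrP}}
\newcommand{\imp}{\mathrm{Imp}}

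\begin{document}

\title[Monotone models for connectedness loci]
{Monotone laminational models for\\ connectedness loci of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F20; Secondary 37F10}
\keywords{Complex dynamics; laminations; connectedness locus; critical portrait}

\begin{abstract}
For every $d\ge 2$ we map the entire degree $d$ connectedness locus,
continuously and with connected fibers, onto a locally connected quotient
of the space of critical portraits. A polynomial is sent to the lamination
generated by its homoclinic leaves. This is the finest continuous invariant
that ignores changes of the rational lamination in finitely many periods.
We also extend the local ``pinched polydisk'' model of Blokh, Oversteegen,
Ptacek and Timorin to a global model for all dendritic polynomials of any
degree.
\end{abstract}

\maketitle

\section{Introduction}

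Let $\poly_d$ be the space of monic centered complex polynomials of degree
$d\ge2$. Those with connected Julia sets form a continuum $\M_d$, the
\emph{connectedness locus}. Douady, Hubbard and Thurston described $\M_2$
by a \emph{monotone} map (a continuous map with connected fibers) onto a
combinatorially defined ``pinched disk'', see \cite{Th}. In arbitrary
degree, Blokh, Oversteegen, Ptacek and Timorin \cite{BOPT} found a local
model for certain \emph{dendritic} polynomials, that is, polynomials in
$\M_d$ with only repelling cycles.

In this paper we construct, in every degree, a monotone model of all of
$\M_d$, as well as a global model for all dendritic polynomials. We assume
familiarity with external rays and with invariant geodesic laminations as
presented in \cite[Chapter 2]{BOPT}.

\subsection{Laminations}\label{ss:lam}
Identify the unit circle $\uc$ with $\mathbb R/\mathbb Z$ and set
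$\si(t)=dt$. The map $\si$ acts on chords through their endpoints. The
\emph{period} of a rational angle is the period of the cycle on which it
lands. Let $\Q_n$ be the set of all rational angles of period $n$.

A period $n$ is \emph{good} for $P\in\M_d$ if no ray with angle in $\Q_n$
lands at a point whose orbit contains a critical or a parabolic point. Each
other period accounts for a critical point, so at most $d-1$ periods are
not good. For good $n$, let $\la_n(P)$ be the equivalence relation on $\Q_n$
given by rays landing together. Edges of convex hulls of its classes are
called \emph{leaves} of $P$ of period $n$. Two polynomials are \emph{almost
equal} if their relations $\la_n$ coincide for all large $n$.

A periodic leaf is \emph{homoclinic} if leaves from its grand orbit
accumulate on it from both sides. Let $H(P)$ be the union of the grand
orbits of all homoclinic leaves. The \emph{homoclinic lamination} $\Hc(P)$
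consists of all non-degenerate limits of sequences of leaves from $H(P)$
whose periods tend to infinity. It may be empty. Almost equal polynomials
have the same homoclinic lamination.

These notions also make sense for a critical portrait $\Th$, with equality
of itineraries in place of common landing (Section~\ref{ss:basic}). The
space of critical portraits is denoted by $\crp_d$. Our model is the set
\[
\X_d=\{\Hc(\Th):\Th\in\crp_d\}
\]
with the quotient topology. Its definition does not involve polynomials.

\subsection{Previous work}
By Kiwi \cite{Ki04}, a dendritic polynomial $P$ determines a laminational
equivalence relation $\sim_P$ and its geodesic lamination $\lam_P$. Each
point $z$ of the Julia set corresponds to the convex hull $G_z$ of a
$\sim_P$-class. If the critical points are marked as $c_1,\dots,c_{d-1}$,
the \emph{postcritical tag} of $P$ is
$\Psi_d(P)=G_{P(c_1)}\times\dots\times G_{P(c_{d-1})}$. By
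\cite[Theorem 4.6]{BOPT}, these tags are disjoint or equal near any
polynomial for which the $d-1$ sets $G_{c_i}$ are distinct. A global model
for \emph{cubic} dendritic polynomials was given in \cite{BOPT19}.

Blokh, Oversteegen, Timorin and Wang \cite{BOTW} constructed a locally
connected model of $\M_3$, also as a quotient of the space of critical
portraits. It collapses entire renormalization domains. All its fibers but
one are known to be connected. The problem of finding monotone models in
all degrees is discussed in \cite{BOT}, where a canonical lamination is
associated with every critical portrait.

Kiwi's impressions of critical portraits \cite{Ki97,Ki05} are our main
analytic input. The fibers of our model are related to the molecules
studied in \cite{LP,GZ}. Continuity of related numerical invariants is the
subject of \cite{GT,Gao}. We do not use the last four papers.

\subsection{Overview of the method}
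Homoclinic leaves generate horseshoes, which survive perturbation. Other
periodic leaves can be removed finitely many periods at a time, up to
passing to a limit. This leads to the following counterpart of the rigidity
of perfect parts established in \cite{BOPT}.

\begin{thmR}
The relation $\Hc(\Th)=\Hc(\Th')$ is the smallest closed equivalence
relation on $\crp_d$ that identifies almost equal portraits.
\end{thmR}

To pass to polynomials, we join each point of $\M_d$ to the impression of a
portrait by a continuum of almost equal polynomials. To prove that fibers
are connected, we push the critical values of a portrait around the circle
until they reach a standard position. Finitely many periodic chords act as
obstacles. We show that the smallest obstacle can always be jumped over,
and that every jump is realized by a continuum in $\M_d$.

\subsection{Main applications}

\begin{thmM}
For every $d\ge2$, the space $\X_d$ is a locally connected metrizable
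continuum, and the following holds.
\begin{enumerate}
\item The formula $\pi(P)=\Hc(P)$ defines a continuous surjection
$\pi:\M_d\to\X_d$.
\item Every fiber of $\pi$ is connected.
\item A continuous map from $\M_d$ to a Hausdorff space factors through
$\pi$ if and only if it identifies all pairs of almost equal polynomials.
\item If $P$ is dendritic and the union of finitely many grand orbits of
its leaves is dense in $\lam_P$, then $\Hc(P)=\lam_P$. This applies to all
Misiurewicz polynomials.
\end{enumerate}
\end{thmM}

Here and below degenerate leaves are ignored. By (4), the model
distinguishes the laminations of all Misiurewicz polynomials, however many
times they are renormalizable. On the other hand, $\pi$ collapses
hyperbolic components, so for $d=2$ it is coarser than the pinched disk.
Our fibers differ from those of \cite{BOTW}, and we do not decide whether
the exceptional fiber of that paper is connected.

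We do not claim that $\pi$ distinguishes all dendritic laminations. This is
achieved by the second application. Let $\B_d$ be the set of critically
marked $q\in\poly_d$ with all critical values in $\cdisk$. It is
homeomorphic to $\cdisk^{d-1}$, and the critical values define a branched
covering $\mathrm{cv}:\B_d\to\cdisk^{d-1}$.

\begin{thmD}
Every critically marked dendritic polynomial $P$ of degree $d$ has a
non-empty compact tag $T(P)\subset\B_d$ with
$\mathrm{cv}(T(P))\subset\Psi_d(P)$. Two tags coincide if the polynomials
have the same lamination and the same sets $G_{c_i}$, and are disjoint
otherwise. The tags form an upper semicontinuous partition of their union.
The quotient space is separable and metrizable, and $P\mapsto T(P)$ is a
continuous map onto it.
\end{thmD}

\subsection{Organization of the paper}
Section~\ref{s:gen} relates portraits to polynomials and studies gaps. In
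Section~\ref{s:spec}, we prove the Rigidity Theorem and describe how to
move critical values. The two applications are proved in
Section~\ref{s:app}.

\section{Critical portraits and laminations: general properties}\label{s:gen}

\subsection{Basic definitions}\label{ss:basic}

\begin{dfn}[Portraits]
A \emph{(critical) portrait} is a collection $\Th$ of pairwise disjoint
convex polygons $C$ inscribed in $\uc$, each with $|C|\ge2$ vertices, such
that $\sum(|C|-1)=d-1$ and all vertices of each $C$ have the same image.
These images are the \emph{critical values}. The $d$ components of
$\cdisk\setminus\bigcup\Th$ are \emph{sectors}. We say that $\Th$
\emph{cuts} a chord if the endpoints of the chord lie in two different
sectors.
\end{dfn}

The map $\si$ takes the circle part of a sector injectively, and preserving
circular order, onto $\uc$ minus the values of the adjacent polygons.

Collections of $d-1$ unlinked critical chords without loops form a compact
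polyhedron: they are described by finitely many linear conditions and form
a closed set \cite[Lemma 3.4]{BOPT}. Replacing connected unions of chords
by their convex hulls maps this polyhedron onto $\crp_d$. The quotient
topology is the compact metrizable topology of \cite[Chapter 2]{Ki97}. In
particular, $\crp_d$ is locally connected. Both ``$\Th$ cuts $\ell$'' and
``$\Th$ is disjoint from $\ell$'' are open conditions on $(\Th,\ell)$.

\begin{dfn}[Free chords and leaves]
If the orbit of a point avoids the vertices of $\Th$, its \emph{itinerary}
is the sequence of sectors it visits. Points with a given itinerary form a
\emph{class}. A chord is \emph{free} if it joins two distinct points of a
class. A period $n$ is \emph{good} if $\Q_n$ contains no critical value,
and then $\la_n(\Th)$ is the partition of $\Q_n$ into classes. Leaves,
almost equality, $H(\Th)$ and $\Hc(\Th)$ are defined as in
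Section~\ref{ss:lam}.
\end{dfn}

\begin{lem}\label{l:free}
The following holds for every portrait.
\begin{enumerate}
\item Intersecting free chords have their endpoints in one class.
\item A class containing a rational angle is finite. All its points have
the same period and the same preperiod.
\item Leaves map to leaves. Every leaf has exactly one preimage leaf in
each sector.
\item A free chord of good period that is a limit of other free chords is a
leaf. If it is such a limit from both sides, it is disjoint from all other
leaves.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The chords lie in one sector, so their images intersect again.

(2) If the class contains a periodic point of period $n$, then $\si^n$ maps
the class into itself, preserves circular order and has a fixed point.
Every $\si^n$-orbit in the class is therefore monotone and converges to a
fixed point. By expansion it is eventually constant, and by injectivity it
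is constant. Exchanging the roles of the points shows that all periods are
equal. The preperiodic case follows since $\si$ is injective on classes.

(3) A class of good period has one order preserving lift to each sector,
and this lift is a class.

(4) A diagonal of a class crosses another chord of that class, and so do
all nearby chords. By (1) and (2), diagonals are isolated among free
chords. Likewise, if a class has at least three points, free chords cannot
accumulate on one of its edges from the inner side.
\end{proof}

\subsection{Portraits and polynomials}
Let $g_P$ be the Green function of $P\in\poly_d$, and let $g(P)$ be its
largest value at a critical point. The function $g$ is continuous and
proper. The B\"ottcher coordinate $\phi_P$ is conformal on $\{g_P>g(P)\}$
and depends holomorphically on $P$ \cite{BH}. A ray followed from infinity
is either \emph{smooth} or terminates at a critical or precritical point.
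Smooth rational rays land, at points eventually mapped to repelling or
parabolic cycles.

A rational angle is \emph{stable} for $P$ if its ray is smooth and the
orbit of its landing point reaches a repelling cycle without meeting
critical points. It is \emph{stable} for a portrait if it has an itinerary.
Two stable angles are \emph{equivalent} if their rays land together,
respectively if their itineraries coincide. Stability of a given angle is
an open condition, and equivalence of two stable angles is locally
constant; for polynomials see \cite[Appendix B]{GM}. A period $n$ is good
exactly when all angles in $\Q_n$ are stable. We use this as the definition
outside $\M_d$.

\begin{dfn}[Concordance]
Two objects, each a polynomial or a portrait, are \emph{concordant} if they
induce the same equivalence relation on the angles stable for both.
\end{dfn}

By the preceding remarks, concordance is a closed relation. Concordant
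elements of $\M_d\sqcup\crp_d$ are almost equal.

The \emph{shift locus} consists of polynomials whose critical points all
escape. Such a polynomial is \emph{visible} if at each critical point of
local degree $k$ there terminate $k$ rays, which map to one ray through the
critical value. The angles of these rays form a portrait. The
\emph{impression} $\imp(\Th)$ is the set of all limits in $\M_d$ of visible
polynomials whose portraits tend to $\Th$. By a diagonal argument, the set
of pairs $(\Th,P)$ with $P\in\imp(\Th)$ is compact.

\begin{thm}[Kiwi \cite{Ki97,Ki05}; see also \cite{BFH}]\label{t:kiwi}
Let $\Th=\{C_1,\dots,C_k\}$ be a portrait.
\begin{enumerate}
\item If $t_i>0$ and $d\min t_i>\max t_i$, there is a visible polynomial
with portrait $\Th$ whose critical points satisfy $g_P(c_i)=t_i$.
\item Angles stable for $\Th$ are stable for every visible polynomial with
portrait $\Th$, and the two equivalence relations on them agree.
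\item Impressions are non-empty and connected. They cover the intersection
of $\M_d$ with the closure of the shift locus.
\item If all vertices of $\Th$ are strictly preperiodic, then $\imp(\Th)$
is one point. It is the unique Misiurewicz polynomial for which the rays of
each $C_i$ land at a common critical point.
\end{enumerate}
\end{thm}

By (2), every polynomial in $\imp(\Th)$ is concordant with $\Th$. The next
proposition reaches the rest of $\M_d$. Its proof frees critical points one
at a time, a device familiar from the study of bifurcations (cf.\
\cite{DF}).

\begin{prop}\label{p:escape}
For every $P\in\M_d$ there are $P_0=P,P_1,\dots,P_{d-1}$ and a portrait
$\Th$ such that $P_{d-1}\in\imp(\Th)$, and each pair $P_{i-1},P_i$ lies in
a subcontinuum of $\M_d$ consisting of pairwise concordant polynomials.
\end{prop}

\begin{proof}
We work in the space $\mathbb C^{d-1}$ of critically marked polynomials.
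Let $e(P)$ be the largest $k$ such that $P$ is a limit of polynomials with
$k$ escaping marked critical points. By Theorem~\ref{t:kiwi}(3), it
suffices to show that if $e(P)=k<d-1$, then a continuum as in the statement
joins $P$ to a polynomial with $e>k$.

Suppose first that $k>0$. After renumbering, take $R$ close to $P$ with
$c_1,\dots,c_k$ escaping. Choose $N$ with $d^Ng_R(c_i)>3g(R)$ for $i\le k$.
The function $Q\mapsto g_Q(c_i)$ is pluriharmonic where it is positive. It
vanishes on the boundary of that set, so it is not locally constant there.
Hence, after perturbing $R$, the numbers $w_i=\phi_R(R^N(c_i))$ have
irrational angles. The $k$ equations $Q^N(c_i)=\phi_Q^{-1}(w_i)$ define a
closed analytic subset of $\{g<2g(R)\}$ of positive dimension at $R$. Let
$Y$ be the normalization of a closed irreducible curve through $R$ in this
subset. If $k=0$, take $R=P$ and let $Y$ be a complex line through $R$.

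Let $Y_0\subset Y$ be the set where $c_{k+1},\dots,c_{d-1}$ do not escape.
It is compact, since $g=g(R)$ on it. By maximality of $k$, it contains a
neighborhood of $R$. Let $\Omega\ni R$ be a component of its interior.
Since $Y$ is connected and not compact, $\Omega$ has a boundary point, and
$e>k$ at this point.

All rational rays are smooth throughout $\Omega$. Their points at a fixed
potential are holomorphic functions on $\Omega$. By Vitali's theorem, so
are their landing points. If two stable angles are equivalent at some point
of $\Omega$, their rays land together nearby, and hence on all of $\Omega$.
Thus the polynomials in $\ol\Omega$ are pairwise concordant. A Hausdorff
limit of the continua $\ol\Omega$ as $R\to P$ has the required properties,
because the set $\{e>k\}$ is closed.
\end{proof}

\subsection{Complete families and their gaps}\label{ss:gaps}

\begin{dfn}[Complete families]
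A \emph{complete family} for $\Th$ is a union $\La$, possibly empty, of
grand orbits of leaves of $\Th$. We write $\ol\La$ for its closure in the
space of non-degenerate chords.
\end{dfn}

By \cite[Corollary 3.20]{BMOV}, the family $\ol\La$ is a sibling invariant
lamination. In particular, each of its chords has $d$ pairwise disjoint
preimages in $\ol\La$. We will use two general facts about such laminations
\cite[Lemmas 2.25 and 2.28]{BOPT}. If one endpoint of a chord of $\ol\La$
is periodic, the other has the same period. A periodic gap has finitely
many periodic edges.

\begin{lem}\label{l:transfer}
Suppose that a portrait $\Th^*$ cuts no leaf from $\La$ and that $n$ is
good for $\Th^*$. Then every chord of $\ol\La$ with endpoints in $\Q_n$ is
free for $\Th^*$, and all its $\Th^*$-free preimages belong to $\ol\La$.
\end{lem}

\begin{proof}
The endpoints have itineraries and no image of the chord is cut, so the
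chord is free. The same applies to its $d$ disjoint preimages in $\ol\La$.
There are no further free preimages, since each sector contains only one.
\end{proof}

Let $S\subset\La$ be finite and forward invariant. Let $\wt S\supset S$
consist of all leaves mapped into $S$. The closures of the parts into which
$S$ cuts the open disk are the \emph{pieces} of $S$, and similarly for
$\wt S$. A portrait is \emph{adapted} if it is disjoint from all leaves of
$\wt S$; an example is $\Th$.

Each sector of an adapted portrait contains one order preserving copy of
$S$. Consequently, $\si$ extends to an orientation preserving covering from
the boundary of any piece $\wt V$ of $\wt S$ onto the boundary of a piece
$V$ of $S$. If its degree is $\delta$, then the polygons lying in $\wt V$
cut $\wt V$ into $\delta$ parts. Each part contains exactly one preimage of
every point of $\partial V$ other than the values of these polygons. If
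$\delta>1$, we call $V$ a \emph{value piece}. Degrees and value pieces do
not depend on the adapted portrait.

As $S$ exhausts $\La$, the pieces $\wt V$ containing a gap $G$ of $\ol\La$
shrink to $G$, and their degrees stabilize at a number $\deg G$. Their
images shrink to $\si(G)$, which is a gap, a chord of $\ol\La$ or a point.
Once the degree has stabilized, $G\cap\uc$ is the full preimage of
$\si(G)\cap\uc$ in $\partial\wt V$. Hence, if $\si(G)$ is a gap, then
$\si:\partial G\to\partial\si(G)$ is a covering of degree $\deg G$.

Call a periodic gap \emph{hyperbolic} if its cycle contains a gap of degree
greater than one. Such a cycle contains a polygon of $\Th$, so there are at
most $d-1$ of them. The standard semiconjugacy of a circle covering to a
linear map gives monotone degree one maps $\psi_G:\partial G\to\uc$, for
all hyperbolic gaps $G$, with
\[
\psi_{\si(G)}\circ\si=(\deg G)\,\psi_G .
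\]
They collapse edges, since edges map homeomorphically to edges.

If a fiber of $\psi_G$ contains a periodic vertex, then an iterate of $\si$
maps the fiber into itself, injectively and preserving order. As in
Lemma~\ref{l:free}(2), this iterate fixes all vertices in the fiber. So
\emph{such a fiber is a point or a finite chain of edges whose vertices are
periodic of one period}. Periods of periodic vertices in the fibers
$\psi_G^{-1}(0)$ are called \emph{special}. There are at most $d-1$ of
them.

\begin{dfn}[Inner chords]
A chord with periodic endpoints is \emph{inner} if it lies in a hyperbolic
gap $G$ and $\psi_G$ takes distinct non-zero values at its endpoints.
\end{dfn}

\begin{lem}\label{l:inner}
Let $m$ be a chord with periodic endpoints of a non-special period $n$,
whose images cross no leaf from $\La$. Then either $m$ is inner, or its
endpoints are joined by a finite chain of chords of $\ol\La$ of period $n$.
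\end{lem}

\begin{proof}
We may assume that $m\notin\ol\La$. Then each image of $m$ lies in a unique
gap, and these gaps form a cycle. If all of them have degree one, they are
disjoint from $\Th$. Their vertices then have common itineraries, and
Lemma~\ref{l:free}(2) gives the chain. Otherwise the gaps are hyperbolic,
and we use the above description of fibers.
\end{proof}

Let $m$ be inner. By periodicity, all its images $m_j\subset G_j$ are
inner. Let $I_j$ be the closed circle arc cut off by $m_j$ that contains no
vertex with $\psi_{G_j}=0$. The vertices of $G_j$ in $I_j$ are mapped by
$\psi_{G_j}$ onto an arc, whose length we denote by $\|I_j\|$. Choose $j$
such that $\|I_j\|$ is minimal and $\deg G_{j-1}>1$. This is possible
because steps of degree one preserve length. Set
\[
I(m)=I_j,\qquad G(m)=G_j,\qquad \|m\|=\|I_j\| .
\]
Say that $S$ is \emph{large} if distinct hyperbolic gaps lie in distinct
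pieces of $S$, and each hyperbolic gap has the same degree as the piece of
$\wt S$ containing it. In that case let $V(m)$ be the piece of $S$
containing $G(m)$. It is a value piece. The next lemma is a relative
version of the classical fact that the shortest sector of a periodic orbit
portrait contains a critical value \cite{GM,Mi}.

\begin{lem}\label{l:key}
Let $S$ be large. If an inner chord $m$ is free for an adapted portrait,
then this portrait has a critical value in $I(m)\cap V(m)$.
\end{lem}

\begin{proof}
Suppose not. Let $A$ be the arc of $\partial V(m)$ cut off by $m_j$ on the
side of $I_j$. Let $\wt V\supset G_{j-1}$ be a piece of $\wt S$; its degree
is $\delta=\deg G_{j-1}>1$. The $\delta$ lifts of $A$ to $\partial\wt V$
avoid the polygons, so there is one in each of the $\delta$ parts of
$\wt V$. The free chord $m_{j-1}$ lies in one part. Hence it joins the
endpoints of one lift $A'$. The vertices of $G_{j-1}$ in $A'$ map
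bijectively and monotonically onto those of $G_j$ in $A$. Therefore
$\psi_{G_{j-1}}$ does not vanish at them, and
$\|I_{j-1}\|=\|I_j\|/\delta$. This contradicts the choice of $j$.
\end{proof}

\begin{dfn}[Terminal portraits]\label{d:term}
Let $S$ be large and let $N$ be a finite set of inner chords. In each value
piece $V$ choose an irrational angle $u_V$ outside all arcs $I(m)$ with
$m\in N$ and $V(m)=V$. If $V$ contains a hyperbolic gap $G$, a vertex at
which $\psi_G$ is irrational and close to $0$ will do. The corresponding
\emph{terminal portrait} consists of the convex hulls of the sets
$\si^{-1}(u_V)\cap\wt V$, taken over all pieces $\wt V$ of degree greater
than one, where $V$ is the image of $\wt V$.
\end{dfn}

This is the only adapted portrait whose critical values are the points
$u_V$. By Lemma~\ref{l:key}, no chord from $N$ is free for it.

\section{Special types of laminations and portraits}\label{s:spec}

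\subsection{Homoclinic laminations}
We start with the snap-back repeller construction \cite{Ma}, carried out in
the space of chords.

\begin{lem}\label{l:horse}
Let $m$ be a periodic leaf of $\Th$ that is not isolated in its grand
orbit. Then every neighborhood of $m$ contains a Cantor set $K\ni m$ of
chords with the following properties.
\begin{enumerate}
\item All chords of $K$ are free for all portraits in some neighborhood of
$\Th$.
\item Every non-empty open subset of $K$ contains infinitely many periodic
chords and has an iterated image containing $K$.
\item If a portrait $\Th^*$ cuts no chord in the forward orbit of $K$, then
all but finitely many periodic chords of $K$ are homoclinic leaves of
$\Th^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\si^p$ fix the endpoints of $m$. Let $B$ be a small closed square
neighborhood of $m$, and let $f:B\to B$ be the inverse branch of $\si^p$
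fixing $m$. Take a leaf $\ell\ne m$ in the interior of $B$ with
$\si^r(\ell)=m$. Let $h$ be the inverse branch of $\si^r$ taking $m$ to
$\ell$. For large $q$, the contractions $f_0=f^q$ and $f_1=h\circ f^q$ map
$B$ onto disjoint subsets of $B$. Let $K$ be the Cantor set they generate.
Then (2) is clear. The forward orbit of $K$ is compact and stays close to
the finite orbit of $\ell$, which gives (1).

By Lemma~\ref{l:free}(4), leaves of $\Th$ are dense in $K$. So the chords
of $K$ do not cross. Being close to $m$, they are linearly ordered, and
$f_0,f_1$ are monotone for this order. Let $m'\in K$ be periodic and
different from the two extreme chords. Its itinerary under $f_0,f_1$ is
eventually periodic, so $m'$ is the image of a fixed point of a word in
$f_0,f_1$. Since the orbit of $m'$ is periodic, so is this itinerary, and
$m'$ is itself fixed by a word. Iterating this word on $K$ shows that $K$
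accumulates on $m'$ from both sides. The images of $m'$ under all words are
iterated $\si$-preimages of $m'$ and are dense in $K$. If the period of
$m'$ is good for $\Th^*$, they are free for $\Th^*$, and they are leaves by
Lemma~\ref{l:free}(4). This proves (3).
\end{proof}

\begin{cor}\label{c:homo}
Let $\Th$ be a portrait.
\begin{enumerate}
\item The lamination $\Hc(\Th)$ is the closure of $H(\Th)$, even after
finitely many periods are discarded. It contains every periodic leaf that
is not isolated in its grand orbit.
\item Each leaf from $H(\Th)$ belongs to $\Hc(\Th^*)$ for all $\Th^*$
sufficiently close to $\Th$.
\item If $\Th^*$ cuts no leaf from $H(\Th)$, then
$\Hc(\Th)\subset\Hc(\Th^*)$.
\end{enumerate}
\end{cor}

\begin{proof}
In Lemma~\ref{l:horse} we have $K\subset\Hc(\Th^*)$ for $\Th^*$ near $\Th$.
If $K$ is small, the same holds for its pullback along the orbit of a given
leaf that eventually maps to $m$. This gives (1) and (2). In (3), the
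leaves from $H(\Th)$ of periods good for $\Th^*$ belong to $H(\Th^*)$ by
Lemmas~\ref{l:transfer} and~\ref{l:free}(4).
\end{proof}

\subsection{Laminations generated by one leaf}

\begin{lem}\label{l:finite}
Let $s$ be a leaf of $\Th$. The closure of the grand orbit of $s$ contains
only finitely many periodic leaves of $\Th$ that are not in $\Hc(\Th)$.
\end{lem}

\begin{proof}
Let $m$ be such a leaf, of period different from that of $s$. By
Corollary~\ref{c:homo}, it is isolated in its grand orbit $\La_m$. Write
$x\equiv_m y$ if no leaf from $\La_m$ crosses $\ol{xy}$. This relation is
preserved by $\si$. Indeed, if a leaf separates $\si(x)$ from $\si(y)$,
then the arc $(x,y)$ contains an odd number of preimages of its endpoints,
so one of its $d$ preimage leaves separates $x$ from $y$.

Choose leaves $s_k\to m$ from the grand orbit of $s$, converging
monotonically from one side, with no leaf from $\La_m$ between $s_1$ and
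$m$. Let $x$ be an endpoint of $s_1$. It is $\equiv_m$-related to the
endpoints of $m$ and of all $s_k$. Hence the leaves $\si^i(s_k)$ approach
$\si^i(m)$ from the side containing $\si^i(x)$. Let $J_i$ be the circle arc
on the other side of $\si^i(m)$. If $J_i$ contains no vertex of $\Th$, then
it maps homeomorphically onto $J_{i+1}$. By expansion, $J_i$ contains the
vertices of a polygon for infinitely many $i$.

Let $E$ be the finite set of periodic endpoints in the orbit of $s$.
Replacing $m$ and $x$ by suitable images, we obtain $x\in E$ and $C\in\Th$
such that $m$ separates $x$ from $C$, and $x$ is $\equiv_m$-related to the
endpoints of $m$. For $z\in E$, let $A_m(z)$ be the set of polygons not
separated from $z$ by a leaf from $\La_m$. There are finitely many
possibilities for the data $(x,C,A_m)$. So it suffices to show that leaves
$m,m'$ of different periods cannot have the same data.

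Suppose they do. They are disjoint and both separate $x$ from $C$, so we
may assume that $m$ separates $x$ from an endpoint $y$ of $m'$. Denote
$\si^i$-images by the subscript $i$, and suppose that $m_i$ separates $x_i$
from $y_i$. Since $x_i\equiv_{m'}y_i$, every polygon meeting $\ol{x_iy_i}$
belongs to $A_{m'}(x_i)=A_m(x_i)$. Such a polygon lies on the same side of
$m_i$ as $x_i$. Therefore $m_i$ and $y_i$ lie in one sector.

If $\ol{x_iy_i}$ meets no polygon, put $z=x_i$. Otherwise let $z$ be a
vertex, in the closure of this sector, of the last polygon met on the way
to $y_i$. Then $z\equiv_m x_i$, and $m_i$ separates $z$ from $y_i$. Since
circular order is preserved on the sector, $m_{i+1}$ separates $\si(z)$
from $y_{i+1}$. As $\si(z)\equiv_m x_{i+1}$, it separates $x_{i+1}$ from
$y_{i+1}$ too. By induction, $y$ has the same itinerary as the endpoints of
$m$. This contradicts Lemma~\ref{l:free}(2).
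\end{proof}

\subsection{Proof of the Rigidity Theorem}
We first realize a complete family by a portrait with almost no additional
leaves.

\begin{lem}\label{l:central}
For every complete family $\La$ there is a portrait $\Th_\La$ with the
following property. For all but at most $2(d-1)$ periods $n$, the period
$n$ is good for $\Th_\La$, and $\la_n(\Th_\La)$ is generated by the chords
of $\ol\La$ with endpoints in $\Q_n$.
\end{lem}

\begin{proof}
Let large sets $S$ exhaust $\La$, and let finite sets $N$ exhaust the inner
chords. Let $\Th_\La$ be a limit point of the terminal portraits. It cuts
no leaf from $\La$, and no inner chord is free for it.

Let $n$ be good for $\Th_\La$ and not special. By Lemma~\ref{l:transfer},
the chords of $\ol\La$ with endpoints in $\Q_n$ are free for $\Th_\La$.
Conversely, let $m$ be a periodic leaf of $\Th_\La$ of period $n$. Suppose
that it crosses some $\ell\in\La$. Both chords are free for one of our
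terminal portraits, so $\ell$ has period $n$. Then $\ell$ is free for
$\Th_\La$, which is impossible since $m$ is an edge of its class. Thus
Lemma~\ref{l:inner} applies, and the endpoints of $m$ are joined by a chain
in $\ol\La$. By Lemma~\ref{l:transfer}, such chains lift within $\ol\La$ to
every sector. This takes care of preperiodic leaves.
\end{proof}

\begin{proof}[Proof of the Rigidity Theorem]
Suppose that $\Th_k\to\Th$, $\Th'_k\to\Th'$ and $\Hc(\Th_k)=\Hc(\Th_k')$.
By Corollary~\ref{c:homo}(2), a leaf from $H(\Th)$ lies in $\Hc(\Th'_k)$
for large $k$. So it is not cut by $\Th_k'$, and hence not by $\Th'$. By
Corollary~\ref{c:homo}(3) and symmetry, $\Hc(\Th)=\Hc(\Th')$. Thus our
relation is closed.

Now let $\approx$ be any closed equivalence relation that identifies almost
equal portraits. Given $\Th$, let $\La_k$ consist of $H(\Th)$ and all
leaves of $\Th$ of period at most $k$. Set $\Th_k=\Th_{\La_k}$. By
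Lemmas~\ref{l:finite} and~\ref{l:transfer}, the laminations $\ol{\La_k}$
and $\Hc(\Th)$ have the same chords with endpoints in $\Q_n$ for all large
$n$. By Lemma~\ref{l:central}, all $\Th_k$ lie in one almost equality
class, which depends only on $\Hc(\Th)$.

On the other hand, $\la_n(\Th_k)=\la_n(\Th)$ for all $n\le k$ with at most
$3(d-1)$ exceptions. Pass to a subsequence converging to a portrait
$\Th_\infty$. All but $3(d-1)$ periods are non-exceptional infinitely often
along it, so $\Th_\infty$ is almost equal to $\Th$. Hence
$\Th\approx\Th_\infty\approx\Th_1$. The $\approx$-class of $\Th$ therefore
depends only on $\Hc(\Th)$.
\end{proof}

\subsection{Flips}

\begin{dfn}[Flips]
Two portraits differ by a \emph{flip} if their impressions meet a
subcontinuum of $\M_d$ whose elements are almost equal to both portraits.
\end{dfn}

Select a critical value $v$ of a portrait $\Th$, and call the polygons with
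other values \emph{frozen}. They cut the disk into regions. A region whose
arcs have total length $k/d$ contains exactly $k$ preimages of any angle
$u$ that is not a frozen value. Let $\Th[u]$ consist of the frozen polygons
and the convex hulls of these sets of preimages with $k\ge2$. Counting
vertices shows that it is the only portrait made of the frozen polygons and
polygons with value $u$. In particular, $\Th[v]=\Th$.

The portrait $\Th[u]$ depends continuously on $u$. As $u$ tends to a frozen
value from one side, it converges to a portrait in which the two values
have merged. We write $a^-$ and $a^+$ for angles slightly before and
slightly after $a$.

\begin{lem}\label{l:flip1}
Suppose that all critical values of $\Th[a]$ are strictly preperiodic, and
that the frozen ones have periods different from that of $a$. If $\ol{ab}$
is free for $\Th[a]$, then $\imp(\Th[a])=\imp(\Th[b])$. Thus the two
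portraits differ by a flip, and their relations $\la_n$ agree for every
good $n$.
\end{lem}

\begin{proof}
Let $P$ be the Misiurewicz polynomial in $\imp(\Th[a])$. The angles $a,b$
have the same period and preperiod. Each critical point of $P$ has either a
different ray period or a larger preperiod. So $a,b$ are stable for $P$,
and by concordance their rays land together.

At a critical point over their landing point, rays over $a$ alternate with
rays over $b$. Replace each vertex over $a$ by the angle of the next ray
over $b$. The result is a portrait, necessarily $\Th[b]$. By
Theorem~\ref{t:kiwi}(4), its impression is $\{P\}$. Finally, $P$ and both
portraits have the same good periods.
\end{proof}

The next lemma replaces the fact that two parameter rays land at the root
of a wake of $\M_2$ (cf.\ \cite{Mi}).

\begin{lem}\label{l:flip2}
Suppose that all frozen values are irrational. Let $m$ be a chord with
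periodic endpoints of period $n$, and let $E$ be the union of their orbits.
Suppose that $a\in E$, and that $m$ is free for $\Th[a^+]$ but not for
$\Th[a^-]$. Then there is $b\in E$ such that:
\begin{enumerate}
\item $m$ is free for $\Th[b^-]$ but not for $\Th[b^+]$;
\item $\la_r(\Th[a])=\la_r(\Th[b])$ for all $r\ne n$;
\item $\Th[a]$ and $\Th[b]$ differ by a flip.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Th[a]=\{C_1,\dots,C_k\}$, where $C_1,\dots,C_j$ are frozen with
values $w_1,\dots,w_j$. Fix $t>0$. Let $R$ be visible with portrait
$\Th[a]$, with $g_R(c_i)=t$ for $i\le j$ and $g_R(c_i)=2t/3$ for $i>j$.

\emph{Step 1: a slice.} Consider the $k$-dimensional space of marked
polynomials with $P'(z)=d\prod(z-c_i)^{|C_i|-1}$. On the open set where
$g(P)<dt$ and $g_P(c_i)<t$ for $i>j$, impose the $k-1$ equations
\[
P(c_i)=\phi_P^{-1}\bigl(e^{dt+2\pi\sqrt{-1}\,w_i}\bigr)\quad(i\le j),\qquad
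P(c_{j+1})=\dots=P(c_k).
\]
Let $Y$ be the normalization of a closed irreducible curve through $R$ in
the solution set. The function $h=g_P(c_k)$ is a proper map $Y\to[0,t)$.

For a vertex of a frozen polygon $C_i$, the point of potential $t$ on the
corresponding ray is holomorphic on $Y$, by Vitali's theorem. It is a
preimage of $P(c_i)$. Near $R$, the only such preimage close to $c_i$ is
$c_i$ itself. So this ray terminates at $c_i$ throughout $Y$.

The function $\phi_P(P(c_k))$ is a proper holomorphic map from $\{h>t/d\}$
onto a round annulus. Choose $t'\in(t/d,t)$ such that it has no critical
point on $\{h=t'\}$. Then $Y'=\{h\le t'\}$ is a compact bordered surface.
The angle $u$ of $P(c_k)$ is an orientation preserving covering
$\partial Y'\to\uc$. If $u$ is not a frozen value, the corresponding
polynomial is visible, because all its critical values have potential
greater than $t$. Counting multiplicities shows that its polygons at
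potential $t$ are exactly $C_1,\dots,C_j$. Hence its portrait is $\Th[u]$.

\emph{Step 2: a continuum.} Let $Z\subset Y'$ be the compact set on which
some angle from $E$ is not stable. Its intersection with $\partial Y'$ lies
over $E$ and is finite. On $Y'\setminus Z$, set $\chi=1$ if the rays of $m$
land together, and $\chi=0$ otherwise. This function is locally constant.
Along $\partial Y'$, it jumps by $+1$ at every point over $a$. Let $\Gamma$
be the component of $Z$ through one such point.

Split $Z$ into disjoint compact sets $Z_1\supset\Gamma$ and $Z_0$ so that
$Z_1\cap\partial Y'=\Gamma\cap\partial Y'$. Let $\rho:Y'\to[0,1]$ be
continuous, equal to $1$ near $Z_1$ and to $0$ near $Z_0$. Then $\chi\rho$
modulo $1$ extends continuously to a map $Y'\to\mathbb R/\mathbb Z$. Its
degree on $\partial Y'$ is therefore zero. This degree is minus the sum of
the jumps of $\chi$ on $\Gamma\cap\partial Y'$. So $\Gamma$ contains a
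boundary point with jump $-1$. Its angle $b\in E$ satisfies (1).

At a point of $Z$, a ray from $E$ either is not smooth or lands at a
parabolic point. The frozen critical orbits escape along irrational rays.
So the orbit of $P(c_k)$ either escapes along rays of period $n$ or is
attracted to that parabolic cycle. There are no other critical orbits, and
hence all periods $r\ne n$ are good. Thus $\la_r$ is constant on $\Gamma$,
which proves (2).

Finally, let $t\to0$ along a sequence for which $b$ is constant and the
continua $\Gamma$ converge in $\poly_d$. The limit is a subcontinuum of
$\M_d$ meeting both impressions. Each of its elements $Q$ satisfies
$\la_r(Q)=\la_r(\Th[a])$ whenever $r\ne n$ is good for $Q$. This proves (3).
\end{proof}

\subsection{Moving critical values}

\begin{thm}\label{t:move}
Suppose that $\Hc(\Th)=\Hc(\Th')=\Hc$. Let $\W\subset\crp_d$ be an open set
containing all portraits with homoclinic lamination $\Hc$. Then $\Th$ and
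$\Th'$ can be joined within $\W$ by finitely many paths and flips.
\end{thm}

\begin{proof}
Hyperbolic gaps and inner chords will be those of $\Hc$.

\emph{Step 1: the obstacles.} Let $\Th^*\notin\W$. Suppose first that
$\Th^*$ cuts a leaf from $H(\Th)$. By Corollary~\ref{c:homo}(1), we may take
the period of this leaf to be good for $\Th'$. All portraits near $\Th^*$
cut it too.

Otherwise $\Hc\subsetneq\Hc(\Th^*)$. By Lemma~\ref{l:transfer}, some
homoclinic leaf of $\Th^*$ is not in $\Hc$. Apply Lemma~\ref{l:horse} to it,
choosing $K$ disjoint from $\Hc$. The chords of $K$ whose orbits are not
cut by $\Th$ form a closed set. It is nowhere dense in $K$, since otherwise
parts (2) and (3) of that lemma would give $K\subset\Hc$. The same holds
for $\Th'$. So infinitely many periodic chords of $K$ are free for neither
$\Th$ nor $\Th'$. Discarding finitely many, we may assume that they are
homoclinic leaves of $\Th^*$, and that their periods are good for $\Th$ and
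$\Th'$, not special, and not periods of periodic edges of hyperbolic gaps.
They are inner by Lemmas~\ref{l:inner} and~\ref{l:transfer}. All of them
are free on one neighborhood of $\Th^*$.

By compactness we obtain finite sets $S_0\subset H(\Th)$ and $N$ such that
every portrait outside $\W$ cuts a leaf from $S_0$ or has a free chord in
$N$. Each neighborhood of the second kind offers infinitely many chords. So
we can make the periods in $N$ pairwise distinct and different from those
in $S_0$. Let $E$ be the set of endpoints of chords in the orbits of $N$.
Chords in one such orbit are pairwise disjoint by Lemma~\ref{l:free}(4).
Each map $\psi_G$ is injective on $E\cap G$.

Let $\La$ consist of the leaves from $H(\Th)$ whose periods are good for
$\Th'$ and do not occur in $N$. They are pairwise disjoint, they are free
for $\Th'$, and $\ol\La=\Hc$. Choose a large set $S$ with
$S_0\subset S\subset\La$. For each periodic leaf in $S$, add to $S$ two
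nearby leaves from its grand orbit, one on each side, together with their
forward orbits. If they are close enough, they separate it from the
critical values of $\Th$. So we may assume that all edges of value pieces
are strictly preperiodic. Choose points $u_V$ as in
Definition~\ref{d:term}.

\emph{Step 2: states.} A \emph{state} is an adapted portrait with no
critical value in $E$ and no free chord in $N$. Both $\Th$ and $\Th'$ are
states. All states and their limits belong to $\W$. It suffices to join
every state to the terminal portrait.

For a value piece $V$, remove $E$ and the endpoints of edges from
$V\cap\uc$. Call the remaining open arcs \emph{slots}. They are circularly
ordered, and the one containing $u_V$ is \emph{terminal}. Sliding a
critical value within its slot gives a path of states. By merging values,
we may always assume that each slot contains at most one.

For each polygon $C$, count the steps in the positive direction from the
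slot of its value to the terminal slot. Add these numbers with weights
$|C|-1$. If the sum is zero, we slide to the terminal portrait. Otherwise
we show how to decrease it.

Let $\Xi$ be the current state. Select a critical value in a non-terminal
slot of a piece $V$, and let $a$ be the forward end of this slot. The
portrait $\Xi[u]$ is adapted for every non-frozen $u$ in a slot of $V$,
since its polygons can be constructed inside the pieces of $\wt S$.

Suppose that $a$ is the initial point of an edge $\ol{ab}$ of $V$. Perturb
the frozen values to strictly preperiodic angles whose periods occur in
neither $S$ nor $N$. The leaf $\ol{ab}$ is disjoint from its forward
images, so its orbit avoids the vertices of $\Xi[a]$. Hence it is free for
$\Xi[a]$. By Lemma~\ref{l:flip1}, we can flip to $\Xi[b]$, and $\Xi[b^+]$
is a state. The sum has decreased.

Suppose now that $a\in E$ belongs to the orbit of $m\in N$. Passing through
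$a$ does not affect the other chords of $N$, since their periods are
different. If $m$ is not free for $\Xi[a^+]$, we pass through $a$ and the
sum decreases. Otherwise we say that the value is \emph{blocked by $m$}.

\emph{Step 3: the smallest obstacle.} It remains to consider the case when
all values in non-terminal slots are blocked. Among the blocking chords
choose $m$ with the least $\|m\|$.

\smallskip
\noindent\textbf{Claim.} \emph{No critical value of $\Xi$ lies in
$I(m)\cap V(m)$.}
\smallskip

Let $w$ be such a value. Its slot lies in $I(m)$, so it is not terminal.
Thus $w$ is blocked by some $m'$ at a point $a'\in I(m)$. Let $\ell$ be the
chord in the orbit of $m'$ with endpoint $a'$. Since $S$ is large, $\ell$
lies in $G(m)$.

If $m'\ne m$, advance both $w$ and a value blocked by $m$ just past the
ends of their slots. Then $m$ and $m'$ are both free, so their orbits are
disjoint by Lemma~\ref{l:free}. In any case, $\ell$ either is the chord
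bounding $I(m)$ or is disjoint from that chord. The latter would give
$\|m'\|<\|m\|$. So $m'=m$, and $a'$ is the forward end of $I(m)$.

It follows that $w$ is the only critical value in $I(m)\cap V(m)$. After
$w$ passes $a'$, this set contains no critical value, and yet $m$ is free.
This contradicts Lemma~\ref{l:key} and proves the Claim.

Now select a value blocked by $m$ at a point $a$. By the Claim and
Lemma~\ref{l:key}, it lies in $V(m)$, and $a$ is the initial point of
$I(m)$. Perturb the frozen values to irrational angles, and flip from
$\Xi[a]$ to $\Xi[b]$ by Lemma~\ref{l:flip2}. By part (2) of that lemma,
$\Xi[b]$ is adapted and $\Xi[b^+]$ has no free chord in $N\setminus\{m\}$.
By part (1), $\Xi[b^+]$ is a state and $m$ is free for $\Xi[b^-]$. Applying
Lemma~\ref{l:key} and the Claim again, we get $b^-\in I(m)\cap V(m)$. So
the selected value has advanced without passing the terminal slot, and the
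sum has decreased.
\end{proof}

\section{Applications: spaces of polynomials}\label{s:app}

We will use the following facts about a dendritic polynomial $P$, see
\cite{Ki04} and \cite[Lemma 3.21 and the proof of Lemma 3.25]{BOPT}. The
lamination $\lam_P$ is perfect, and its gaps are convex hulls of finite
classes. On rational angles, $\sim_P$ is the relation of landing together.
Every arc of the dendrite $\uc/{\sim_P}$ contains rational classes of
arbitrarily large periods. Hence any two classes are separated by leaves of
arbitrarily large periods, and such leaves are dense in $\lam_P$.

In each critical class, take all preimages of one point of its image. This
gives a portrait, which we call \emph{inscribed} in $\lam_P$.

\subsection{The connectedness locus}

\begin{proof}[Proof of the Theorem on the Monotone Model]
By the Rigidity Theorem, $\X_d$ is a Hausdorff quotient of $\crp_d$. So it
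is compact, metrizable and locally connected. It is connected by (1), since
$\M_d$ is connected.

(1) By Proposition~\ref{p:escape}, every $P\in\M_d$ is linked to a portrait
$\Th$ by a chain of $d$ concordances. Thus $\Hc(P)=\Hc(\Th)\in\X_d$. If
$P^k\to P$, then along a subsequence the corresponding chains converge to a
chain of concordances from $P$ to a portrait. Along this subsequence
$\pi(P^k)\to\pi(P)$, which proves continuity. The map is onto because
impressions are non-empty.

(2) Suppose that a fiber is covered by disjoint open sets
$U_0,U_1\subset\M_d$, each of which meets it. Let $\W$ be the set of
portraits $\Th$ with $\pi^{-1}(\Hc(\Th))\subset U_0\cup U_1$. It is open,
since $\pi$ is a closed map. Give $\Th\in\W$ the color $i$ if the connected
set $\imp(\Th)$ lies in $U_i$. The color is locally constant, because the
set of pairs $(\Th,P)$ with $P\in\imp(\Th)$ is compact. It is preserved by
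flips, because the continuum of a flip lies in one fiber. By
Theorem~\ref{t:move}, all portraits corresponding to our fiber have the
same color. However, by Proposition~\ref{p:escape}, every component of the
fiber contains an impression. So both colors occur, a contradiction.

(3) The map $\pi$ identifies almost equal polynomials. Conversely, suppose
that $F$ does so. Then $F$ is constant on impressions and induces a
continuous map on $\crp_d$, which identifies almost equal portraits. By the
Rigidity Theorem, this map descends to a continuous map $\widehat F$ on
$\X_d$. By Proposition~\ref{p:escape}, we have $F=\widehat F\circ\pi$.

(4) Let $\Th$ be inscribed in $\lam_P$. It has the same good periods as $P$,
and all leaves of $P$ are free for it. Two angles of period $n$ from
different $\sim_P$-classes are separated by a leaf of another period. By
Lemma~\ref{l:free}, their itineraries differ. So $\la_n(\Th)=\la_n(P)$ for
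all good $n$. By Lemmas~\ref{l:finite} and~\ref{l:transfer}, all leaves of
large period belong to $\Hc(P)$. They are dense in $\lam_P$, and hence
$\Hc(P)=\lam_P$.

If $P$ is Misiurewicz, then by expansion there is $\varepsilon>0$ such that
every arc in its Julia set has an iterate of diameter at least
$\varepsilon$. The Julia set is a dendrite, and landing points of good
periods are dense in each of its arcs. So finitely many of them meet all
subcontinua of diameter at least $\varepsilon$. Their iterated preimages
meet every arc, and the corresponding leaves are dense in $\lam_P$.
\end{proof}

\subsection{The space of all dendritic polynomials}
Spaces of polynomials with critical values in a given region are studied in
\cite{TBG,DM}. Under the rescaling $q(z)\mapsto s^dq(z/s)$, $s>0$, the
function $\max|q(c_i)|$ is multiplied by $s^d$, and it vanishes only at
$z^d$. Hence $\B_d$ is a closed ball of real dimension $2d-2$.

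For a chord $\ell$, let $\hat\ell$ be its union with the two radial rays
from its endpoints to infinity. If $\si(\ell)$ is non-degenerate and
contains no critical value of $q\in\B_d$, then the preimage of
$\widehat{\si(\ell)}$ consists of $d$ disjoint curves going to infinity at
both ends. Say that $q$ \emph{realizes} $\ell$ if one of them, denoted by
$L_q(\ell)$, has the endpoints of $\ell$ as its asymptotic directions.

\begin{dfn}[Tags]
A chord $\ell$ is \emph{regular} for a marked dendritic polynomial $P$ if
its endpoints are rational and $\sim_P$-equivalent, and all preimages of
the endpoints of $\si(\ell)$ are stable. The tag $T(P)$ consists of all
$q\in\B_d$ that realize every regular chord $\ell$ in such a way that, for
each $i$, the $i$-th critical point of $q$ lies on the same side of
$L_q(\ell)$ as $G_{c_i}$ does of $\ell$.
\end{dfn}

All leaves of $P$, in the sense of Section~\ref{ss:lam}, are regular. The
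tag depends only on $\lam_P$ and the sets $G_{c_i}$.

\begin{proof}[Proof of the Global Pinched Polydisk Model]
Let $\Th$ be inscribed in $\lam_P$. By \cite{TBG}, there is a polynomial
$q$ with critical values on $\uc$ such that the lifts of the radial rays
that end at its critical points form the portrait $\Th$. These lifts cut
the plane into $d$ regions corresponding to the sectors, and $q$ is
injective on each. Regular chords are disjoint from $\Th$. So $q$, suitably
marked, belongs to $T(P)$.

Now let $q\in T(P)$ be arbitrary, and let $\ell$ be a leaf of $P$. The
curves realizing the $d$ preimage leaves make up $q^{-1}(\hat\ell)$. The
complementary region containing the $i$-th critical point of $q$ reaches
infinity in the directions of the vertices of $G_{c_i}$. Hence $\ell$ does
not separate the $i$-th critical value from $G_{P(c_i)}$. Since leaves
separate distinct classes, $\mathrm{cv}(q)\in\Psi_d(P)$.

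Suppose that marked dendritic polynomials $P_k$ converge to $P$, and that
$q_k\in T(P_k)$ converge to $q$. The map $\Psi_d$ is upper semicontinuous
\cite[Corollary 3.30]{BOPT}, so $\mathrm{cv}(q)\in\Psi_d(P)$. Let $\ell$ be
regular for $P$. Then $\si(\ell)$ contains no critical value of $q$, so its
lifts vary continuously near $q$. By stability, $\ell$ is regular for $P_k$
with large $k$, with the critical sets on the same sides. Thus $q\in T(P)$.
So tags are compact and $T$ is upper semicontinuous.

Suppose that $q\in T(P)\cap T(P')$ and that $\lam_P$ crosses $\lam_{P'}$.
We argue as for the accordions of \cite{BOPT}. Choose crossing leaves
$\ell$ of $P$ and $\ell'$ of $P'$ with periods $n>2n'$. The curves
$L_q(\ell)$ and $L_q(\ell')$ intersect, so $\si(\ell)$ crosses
$\si(\ell')$. Iterating, we may assume that both leaves are periodic. The
finitely many chords $\si^{n'j}(\ell)$ all cross $\ell'$ and do not cross
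each other. Their curves meet $L_q(\ell')$ once each, in the order in which
the chords meet $\ell'$. Since $q$ is a homeomorphism on $L_q(\ell')$, the
images of these chords meet $\si(\ell')$ in the same order. After $n'$
steps we see that $\si^{n'}$ permutes the chords preserving a linear order.
So it fixes $\ell$, which contradicts $n>2n'$.

Thus the two laminations do not cross. A chord belonging to only one of
them would be a diagonal of a finite gap of the other, and hence isolated.
Since both are perfect, $\lam_P=\lam_{P'}$. The sets $G_{c_i}$ agree too,
as no leaf separates them. So tags are disjoint or equal, as stated.

Finally, the values of an upper semicontinuous map that are pairwise
disjoint or equal form an upper semicontinuous partition, the induced map
to the quotient is continuous, and the quotient is separable and metrizable
\cite[Lemma 4.5 and Theorem 4.4]{BOPT}. In our case the first of these
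claims can be seen directly. Let $q_k,q_k'\in T(P_k)$ converge to
$q\in T(P)$ and $q'$. Each leaf of $P$ is realized, with its whole orbit,
by $q_k$ for large $k$. By the crossing argument above, it then crosses no
chord of $\lam_{P_k}$. Leaves of $P$ separate its classes, so the critical
sets of $P_k$ and their images accumulate only in those of $P$. For large
$k$, a given regular chord of $P$ is likewise realized with its orbit by
$q_k$ or squeezed between such leaves. It suffices to treat leaves, since a
limit $q'$ that realizes all leaves of $P$ with the correct sides has
$\mathrm{cv}(q')\in\Psi_d(P)$ and realizes every regular chord, the
distinct preimage classes of its image being separated by leaves. A given
leaf of $P$ lies in a $\sim_{P_k}$-class whose orbit avoids the critical
value sets of $P_k$, so it is regular for $P_k$. It is therefore realized
by $q_k'$, and in the limit by $q'$, with the correct sides. Hence
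$q'\in T(P)$.
\end{proof}

\end{document}
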